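\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{propn}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\ud}{\overline{\delta}}
\newcommand{\VE}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Distances, triangles and sets of positive upper density in $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Magyar's theorem on distances in dense subsets of $\Z^d$, $d\geq5$, to $\Z^3$. A set of positive upper density determines, for some $q$, the distance $q\sqrt n$ for every large $n\not\equiv0,4,7\pmod 8$, except possibly when $\Q(\sqrt{-n})$ has a Landau--Siegel zero. Unconditionally, its squared distances have bounded gaps, and for each non-degenerate lattice triangle $\Delta$ it contains, for some $q$, isometric copies of all large odd dilates of $q\Delta$. The dimension is best possible.
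\end{abstract}
\maketitle

\section{Introduction}

We measure the size of a set $A\subseteq\Z^d$ by its \emph{upper density}
\[\ud(A)=\limsup_{N\to\infty}\frac{|A\cap[-N,N]^d|}{(2N+1)^d},\]
and we write $\operatorname{dist}(A)$ for the set of Euclidean distances between its points.

\subsection{Existing results}

Measurable sets of positive upper density in the plane determine every large distance \cite{FKW}. Bourgain \cite{B} gave a Fourier analytic proof that also applies to simplices, and Huckaba, Lyall and Magyar \cite{HLM} developed it into a dichotomy that yields optimal counts and pinned configurations. In the integer lattice the following analogues are known. Sublattices show that the factor $q$ is needed.

\begin{thm}[Magyar \cite{M1}, see also \cite{LM}]\label{Mag}
Let $d\geq5$ and let $A\subseteq\Z^d$ have positive upper density. There is an integer $q\geq1$ such that $q\sqrt n\in\operatorname{dist}(A)$ for all large integers $n$.
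\end{thm}

\begin{thm}[Magyar \cite{M2} for $d\geq 2k+5$; Lyall, Magyar, Newman and Woolfitt \cite{LMNW}]\label{MagSimp}
Let $d\geq 2k+3$, let $\Delta\subseteq\Z^d$ be a non-degenerate $k$-simplex, and let $A\subseteq\Z^d$ have positive upper density. There is an integer $q\geq 1$ such that $A$ contains an isometric copy of $q\sqrt n\,\Delta$ for all large integers $n$.
\end{thm}

For triangles, Theorem \ref{MagSimp} requires $d\geq7$. Finding one similar copy, at an unspecified scale, is a different problem, for which see \cite{LMP}.

Theorem \ref{Mag} depends on cancellation in the sums $\sum_{|x|^2=n}e^{2\pi i\xi\cdot x}$, which the circle method supplies. Kloosterman's refinement still supplies it when $d=4$ and $n$ is odd, but gives no saving when $d=3$. The equidistribution theorems of Duke and Schulze-Pillot \cite{D,DSP} for ternary forms treat fixed rational frequencies $\xi$, whereas a general dense set also involves irrational ones. We know of no earlier three-dimensional version of either theorem.

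\subsection{New results}

Call a positive integer $n$ \emph{admissible} if $n\not\equiv0,4,7\pmod 8$. These are exactly the squared lengths of primitive vectors in $\Z^3$. Let $\chi_n$ be the Kronecker symbol $\left(\frac{-4n}{\cdot}\right)$. For $0<\kappa<1$, call $n$ \emph{$\kappa$-exceptional} if $L(s,\chi_n)$ has a real zero $s\in(1/2,1)$ with
\[(1-s)\log n<\kappa.\]
An admissible integer that is not $\kappa$-exceptional will be called \emph{$\kappa$-regular}. The conjectured absence of Landau--Siegel zeros, which is much weaker than the Generalized Riemann Hypothesis, implies that for some $\kappa$ no integer is $\kappa$-exceptional.

Our main result is the following.

\begin{thm}[Distances in $\Z^3$]\label{Thm1}
Let $0<\VE,\kappa<1$ and $A\subseteq\Z^3$. There is a positive integer $q\leq C(\VE,\kappa)$ such that, for every sufficiently large $\kappa$-regular $n$, some $v\in\Z^3$ with $|v|=q\sqrt n$ satisfies
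\be\label{c1}
\ud\bigl(A\cap(A-v)\bigr)>\ud(A)^2-\VE.
\ee
\end{thm}

If there are no Landau--Siegel zeros, Theorem \ref{Thm1} covers all large admissible $n$. We have not proved that statement unconditionally. However, the possible exceptions are known to be very sparse, and this gives the following.

\begin{cor}\label{Cor}
If $A\subseteq\Z^3$ has positive upper density, then there is an integer $q\geq1$ for which the set $\mathcal N$ of admissible $n$ with $q\sqrt n\notin\operatorname{dist}(A)$ has these properties.
\begin{itemize}
\item[(a)] Only finitely many elements of $\mathcal N$ have any given squarefree part.
\item[(b)] For large $X$, all elements of $\mathcal N\cap[X,X^2]$ have the same squarefree part.
\end{itemize}
In particular $\mathcal N$ has $O(\log\log X)$ squarefree elements up to $X$, and the set of integers $\{|x-y|^2:x,y\in A\}$ has bounded gaps.
\end{cor}

For integer dilates there are no exceptional scales, and we can also treat triangles.

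\begin{thm}[Triangles in $\Z^3$]\label{Thm2}
Let $\Delta=\{0,v_1,v_2\}\subseteq\Z^3$ with $v_1,v_2$ linearly independent, let $0<\VE<1$, and let $A\subseteq\Z^3$. There is a positive integer $q\leq C(\VE,\Delta)$ such that, for every sufficiently large odd integer $\lm$, some isometric copy $\{0,v,v'\}\subseteq\Z^3$ of $q\lm\Delta$ satisfies
\be\label{c2}
\ud\bigl(A\cap(A-v)\cap(A-v')\bigr)>\ud(A)^3-\VE.
\ee
\end{thm}

Random sets show that the main terms in (\ref{c1}) and (\ref{c2}) are optimal. The restriction at the prime $2$ cannot be dropped. To see this, take $\beta$ normal in base $2$, and let $A$ consist of those $x\in\Z^3$ for which each $\beta x_i$ is within $1/20$ of an integer. Then $A$ has positive density. Fix $q$. A lattice vector of length $2^aq$ has the form $2^av$ with $v\in\Z^3$ and $|v|=q$, and some coordinate of $v/(2q)$ is more than $1/4$ from every integer. Hence $2^aq\notin\operatorname{dist}(A)$ whenever $2^a\beta$ is close enough to $1/(2q)$ modulo $1$, and this happens infinitely often.

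In $\Z^2$ the same argument works with $2^a$ replaced by primes $p\equiv3\pmod4$, since the numbers $p\beta$ are dense modulo $1$ by Vinogradov's theorem. So dense subsets of $\Z^2$ can miss infinitely many odd multiples of every $q$, and the dimension is optimal.

\subsection{Outline of paper}

The framework is that of \cite{B,HLM}, in the arithmetic form used in \cite{M1,LM}. A shortage of configurations at one scale forces spectral mass onto a set that depends on the scale, and the total mass is bounded. This reduction is made in Section \ref{red}. After some preliminaries in Section \ref{prelim}, the two dichotomies are proved in Sections \ref{proof1} and \ref{proof2}. The second uses the device from \cite{HLM} of applying Cauchy--Schwarz to an average over the rotations that fix the remaining vertices.

In place of the circle method we use two estimates, both proved in Section \ref{main}. Proposition \ref{P1} constructs a random rational rotation whose Fourier transform is small outside a set with small \emph{projection onto each coordinate}. Its input is the expansion theorem of \cite{LPS}. The way it plays many primes against one fixed modulus resembles Tao's entropy decrement argument \cite{T}, and its conclusion is in the spirit of \cite{BFLM}.

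After that, it is enough to have an upper bound for the distribution of a single coordinate on the sphere. This is Proposition \ref{P2}, which we prove by the sieve method of Erd\H os \cite{E} and Shiu \cite{S}; compare \cite{H}. Sieve upper bounds were used to rule out concentration, under a similar condition on real zeros, by Khayutin \cite{K}.

\subsection{Further Notation}

We write $X\ll Y$ if $|X|\leq CY$, where $C$ is absolute unless a subscript indicates otherwise. Let $e(t)=\exp(2\pi it)$ and $\T=\R/\Z$. For a number or vector $\xi$, let $\|\xi\|$ be the largest distance from a coordinate of $\xi$ to $\Z$. For $3\times3$ matrices put $\langle B,M\rangle=\sum B_{ij}M_{ij}$, and let
\[\M_q=\{M\in M_3(\Z):M^TM=q^2I\}.\]
Finally, $S_n$ is the set of \emph{primitive} $x\in\Z^3$ with $|x|^2=n$.

\section{Reduction to Two Dichotomy Propositions}\label{red}

\subsection{The dichotomies}

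Given $A\subseteq\Z^3$, Furstenberg's correspondence principle \cite{F} provides a measure-preserving action $T$ of $\Z^3$ on a probability space and an indicator function $f$ with $\int f=\ud(A)$ and
\be\label{corr}
\ud\bigl(A\cap(A-v)\cap(A-v')\bigr)\geq\int f\cdot T^vf\cdot T^{v'}f\qquad(v,v'\in\Z^3).
\ee
This is also true for upper Banach density, and hence so are our results. Let $\rho$ be the spectral measure of $f$ on $\T^3$, defined by
\[\int f\cdot T^vf=\int_{\T^3}e(\xi\cdot v)\,d\rho(\xi).\]
Its total mass is at most $1$, and $\rho(\{0\})\geq\ud(A)^2$. For positive integers $Q,R,n$ put
\[\Omega_{Q,n}=\Omega_{Q,n}(R)=\{\xi\in\T^3: Q\xi\neq0,\ \|RQ\xi\|\leq Rn^{-1/4}\}.\]

\begin{propn}[Dichotomy for distances]\label{dic1}
Given $0<\VE,\kappa<1$, there are positive integers $q_0,R$ such that, for every $A\subseteq\Z^3$, every $Q$ and every $\kappa$-regular $n$, either
\begin{itemize}
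\item[(i)] some $v\in\Z^3$ with $|v|=Qq_0\sqrt n$ satisfies \eqref{c1}, or
\item[(ii)] $\rho(\Omega_{Q,n})\geq\VE/2$.
\end{itemize}
\end{propn}

\begin{propn}[Dichotomy for triangles]\label{dic2}
Given $\Delta$ and $\VE$ as in Theorem \ref{Thm2}, there are positive integers $q_0,R$ such that, for every $A\subseteq\Z^3$, every $Q$ and every odd $\lm\geq1$, either
\begin{itemize}
\item[(i)] some isometric copy $\{0,v,v'\}\subseteq\Z^3$ of $Qq_0\lm\Delta$ satisfies \eqref{c2}, or
\item[(ii)] $\rho(\Omega_{Q,\lm^2})\geq\VE^2/16$.
\end{itemize}
\end{propn}

\subsection{Proof of Theorems \ref{Thm1} and \ref{Thm2}}

Take $q_0,R$ from the relevant proposition, and let $J$ be the least integer exceeding $16/\VE^2$. As $n\to\infty$, the sets $\Omega_{R^j,n}$ decrease to
\[\Omega^{(j)}=\{\xi\in\T^3:R^j\xi\neq0,\ R^{j+1}\xi=0\}.\]
These limits are pairwise disjoint, so $\rho(\Omega^{(j)})\leq1/J$ for some $0\leq j<J$. With $Q=R^j$, alternative (ii) therefore fails at every sufficiently large scale. Both theorems follow with $q=R^jq_0$. \qed

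\subsection{Proof of Corollary \ref{Cor}}

The Landau--Page theorem \cite[Section 11.2]{MV} gives an absolute constant $0<c<1$ such that, for $Y\geq 3$, at most one primitive real character of conductor at most $Y$ has an $L$-function that vanishes in $(1-c/\log Y,1)$. Apply Theorem \ref{Thm1} with $\kappa=c/3$ and $\VE=\ud(A)^2/2$. All large elements of $\mathcal N$ are then $\kappa$-exceptional.

The zeros of $L(s,\chi_n)$ in $(1/2,1)$ are those of the primitive character attached to $\Q(\sqrt{-n})$. For a fixed field they are bounded away from $1$, which gives (a). Taking $Y=X^3$ gives (b).

If $n\equiv1\pmod4$, then $n$ and $n+4$ are admissible and coprime, and are not both squares. Their squarefree parts therefore differ. For large $n$ one of them lies outside $\mathcal N$, so the gaps between squared distances are eventually at most $8q^2$. \qed

\section{Preliminaries}\label{prelim}

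\subsection{Lattice points on spheres}

Put $\Pi(n)=\exp\bigl(\sum_{p\leq n}\chi_n(p)/p\bigr)$.

\begin{lem}\label{count}
If $n>3$ is $\kappa$-regular, then $|S_n|\gg_\kappa\sqrt n\,\Pi(n)$.
\end{lem}

\begin{proof}
By Gauss's theorem \cite[Chapter 4]{G}, $|S_n|$ is $8$ or $12$ times the class number $h(-4n)=2\pi^{-1}\sqrt n\,L(1,\chi_n)$. For $1\leq s\leq 1+1/\log n$ one has
\[\frac{L'}{L}(s,\chi_n)=\frac1{s-s_1}+O(\log n),\]
where $s_1$ is the possible real zero in the classical zero-free region, and the first term is omitted if there is none \cite[Theorem 11.4]{MV}. By regularity the right side is $O(\kappa^{-1}\log n)$. Integrating, and then using the Euler product and Mertens' estimates, we obtain
\[\log L(1,\chi_n)=\log L(1+1/\log n,\chi_n)+O(\kappa^{-1})=\log\Pi(n)+O(\kappa^{-1}).\qedhere\]
\end{proof}

\begin{lem}\label{frame}
If $\lm$ is a positive integer, every $x\in S_{\lm^2}$ is the first column of some $K_x\in\M_\lm$.
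\end{lem}

\begin{proof}
We use Kneser's neighbouring lattice. Since $x$ is primitive, $\Gamma_0=\{y\in\Z^3:\lm\mid x\cdot y\}$ has index $\lm$ in $\Z^3$, and $x/\lm$ has order $\lm$ modulo $\Gamma_0$. Thus $\Gamma=\Gamma_0+\Z x/\lm$ has covolume $1$, and all its inner products are integers. Every positive definite unimodular lattice of rank $3$ has an orthonormal basis, and we may take the unit vector $x/\lm$ as its first member. Since $\lm\Gamma\subseteq\Z^3$, multiplying this basis by $\lm$ gives the columns of $K_x$.
\end{proof}

\subsection{Random rotations modulo a prime}

Identify $\R^3$ with the pure quaternions. Conjugation by any of the six quaternions
\be\label{six}
1\pm2\mathbf i,\qquad1\pm2\mathbf j,\qquad1\pm2\mathbf k
\ee
is a rotation with entries in $\frac15\Z$. Modulo a prime $\ell\equiv1\pmod{20}$ the quaternions become $M_2(\F_\ell)$, the norm becomes the determinant, and the pure quaternions become the matrices of trace zero. Since $5$ is a square modulo $\ell$, the quaternions (\ref{six}) define a symmetric subset of $PSL_2(\F_\ell)$. The theorem of Lubotzky, Phillips and Sarnak \cite{LPS} states that averaging over this subset has norm at most $\sqrt5/3$ on the functions of mean zero in $L^2(PSL_2(\F_\ell))$.

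\begin{lem}\label{modl}
Let $\ell\equiv1\pmod{20}$ be prime and let $t\geq10\log\ell$ be an integer. There is a random matrix $W_\ell\in\M_{5^{2t}\ell}$ such that
\[\E\,e\bigl(\langle B,W_\ell\rangle/\ell\bigr)\ll\ell^{-1/2}\]
for every integer matrix $B\not\equiv0\pmod\ell$.
\end{lem}

\begin{proof}
Write $\ell=a^2+b^2$ and let
\[N=\begin{pmatrix}a^2-b^2&-2ab&0\\2ab&a^2-b^2&0\\0&0&\ell\end{pmatrix}\in\M_\ell.\]
Modulo $\ell$ we have $N\equiv2vw^T$, where $v=(a,b,0)^T$ and $w=(a,-b,0)^T$ are nonzero and have norm zero. Let $U,V$ be independent, each a product of $t$ independent uniform choices from the six rotations above, and set $W_\ell=5^{2t}UNV^T$. Then
\be\label{bil}
\langle B,W_\ell\rangle\equiv2\cdot5^{2t}\,(Uv)\cdot(BVw)\pmod\ell.
\ee

The total variation distance from a $t$-step walk to the uniform measure on $PSL_2(\F_\ell)$ is at most $\ell^{3/2}(\sqrt5/3)^t\leq1/\ell$. At a cost of $O(1/\ell)$, we may therefore treat $U$ and $V$ in (\ref{bil}) as conjugations by independent uniform elements of $SL_2(\F_\ell)$.

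A nonzero vector of norm zero corresponds to a nilpotent matrix
\[c\begin{pmatrix}-y_1y_2&y_1^2\\-y_2^2&y_1y_2\end{pmatrix},\qquad c\neq0,\quad y\in\F_\ell^2\setminus\{0\},\]
and conjugation by $\gamma\in SL_2(\F_\ell)$ replaces $y$ by $\gamma y$. Hence a nonzero linear function of $Uv$, or of $Vw$, is a nonzero binary quadratic form evaluated at a uniform point of $\F_\ell^2\setminus\{0\}$. It follows that $BVw=0$ with probability $O(1/\ell)$. When $BVw\neq0$, the average over $U$ is $O(\ell^{-1/2})$ by the evaluation of Gauss sums.
\end{proof}

\section{Proof of Proposition \ref{dic1}}\label{proof1}

We rely on the following two results, whose proofs are deferred to Section \ref{main}. Here $|Z|$ denotes Lebesgue measure on $\T$.

\begin{propn}[Smoothing by rational rotations]\label{P1}
Given $0<\VE,\eta<1$, there are an integer $q\geq1$, a random matrix $M\in\M_q$, and a finite union of arcs $Z\subseteq\T$ with $0<|Z|\leq\eta$, such that
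\[\bigl|\E\,e(\langle\Xi,M\rangle)\bigr|\leq\VE\]
whenever at least one entry of the real matrix $\Xi$ lies outside $Z$ modulo $1$.
\end{propn}

\begin{propn}[Non-concentration of one coordinate]\label{P2}
Let $Z\subseteq\T$ be a finite union of arcs with $|Z|>0$. There is an integer $H=H(Z)$ such that, if $n$ is admissible and $\beta\in\T$ satisfies $\|b\beta\|>n^{-1/4}$ for all integers $1\leq b\leq H$, then
\[|\{x\in S_n:\beta x_1\in Z\}|\ll|Z|\sqrt n\,\Pi(n).\]
\end{propn}

It is essential that the implied constant in Proposition \ref{P2} does not depend on $Z$. Together the two propositions give a substitute for the usual minor arc estimate.

\begin{lem}[Minor arcs]\label{minor}
Given $0<\VE,\kappa<1$, there are positive integers $q_0,R$ and a random $M\in\M_{q_0}$ with the following property. If $n$ is $\kappa$-regular, and $x$ is uniform on $S_n$ and independent of $M$, then
\[|\E\,e(\xi\cdot Mx)|\leq\VE\qquad\text{whenever}\qquad\|R\xi\|>Rn^{-1/4}.\]
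\end{lem}

\begin{proof}
Apply Proposition \ref{P1} with parameters $\VE/2$ and $\eta$, and put $R=H(Z)!$. The hypothesis on $\xi$ forces $n>3$, and implies that some coordinate $\xi_i$ satisfies the hypothesis on $\beta$ in Proposition \ref{P2}. Now $\xi\cdot Mx=\langle\xi x^T,M\rangle$, and $\xi_ix_1$ is an entry of $\xi x^T$. Conditioning on $x$ and using Lemma \ref{count}, we get
\[|\E\,e(\xi\cdot Mx)|\leq\VE/2+\PP(\xi_ix_1\in Z)\leq\VE/2+O_\kappa(\eta).\]
It remains to take $\eta$ small in terms of $\VE$ and $\kappa$.
\end{proof}

To prove Proposition \ref{dic1}, use Lemma \ref{minor} with $\VE/2$ in place of $\VE$, and put $v=QMx$. Then $|v|=Qq_0\sqrt n$. The multiplier $\E\,e(\xi\cdot v)$ equals $1$ where $Q\xi=0$, and has modulus at most $\VE/2$ at all other points outside $\Omega_{Q,n}$. Therefore
\[\E\int f\cdot T^vf\geq\ud(A)^2-\VE/2-\rho(\Omega_{Q,n}).\]
If (ii) fails, the right side exceeds $\ud(A)^2-\VE$, and (i) follows from (\ref{corr}) with $v'=0$. \qed

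\section{Proof of Proposition \ref{dic2}}\label{proof2}

We first extend Lemma \ref{minor} from vectors to frames.

\begin{lem}[Minor arcs for frames]\label{minor2}
Let $0<\eta<1$ and let $\mathcal W\subseteq\Z^3\setminus\{0\}$ be finite. There are positive integers $q_1,R$ and, for each odd $\lm\geq1$, a random $M\in\M_{q_1\lm}$ such that
\[|\E\,e(\xi\cdot Mw)|\leq\eta\qquad\text{whenever}\qquad w\in\mathcal W\ \text{ and }\ \|R\xi\|>R\lm^{-1/2}.\]
\end{lem}

\begin{proof}
Take $M'$ and $Z$ from Proposition \ref{P1} with parameters $\eta/2$ and $\eta/8$. Choose a trigonometric polynomial $\sum_hc_he(h\theta)\geq1_Z(\theta)$ with $c_0\leq\eta/4$. Then take $M''$ and $R''$ from Lemma \ref{minor}, with $\kappa=1/2$ and $\VE=\eta/(4\sum|c_h|)$.

The character $\chi_{\lm^2}$ is induced by the non-principal character modulo $4$, whose $L$-function is positive for $s>0$. So $\lm^2$ is $\kappa$-regular. Let $x$ be uniform on $S_{\lm^2}$, with $M',M'',x$ independent, and use Lemma \ref{frame} to define
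\[M=M''K_xM'.\]
We have $\xi\cdot Mw=\langle\Xi,M'\rangle$ with $\Xi=(M''K_x)^T\xi\,w^T$, and $\Xi_{1j}=w_j\,\xi\cdot M''x$. Choosing $j$ with $w_j\neq0$ gives
\[|\E\,e(\xi\cdot Mw)|\leq\frac\eta2+\PP(\Xi_{1j}\in Z)\leq\frac{3\eta}4+\sum_{h\neq0}|c_h|\,\bigl|\E\,e(hw_j\xi\cdot M''x)\bigr|.\]
Let $R$ be a positive common multiple of the finitely many nonzero integers $R''hw_j$ that can occur. If $\|R\xi\|>R\lm^{-1/2}$, then $\|R''hw_j\xi\|>R''\lm^{-1/2}$ in every term. The last sum is then at most $\eta/4$.
\end{proof}

We now prove Proposition \ref{dic2}. Put $\eta=\VE^2/16$ and $k=\lceil1/\eta\rceil$. Conjugation by the quaternions $a+v_1$, for $1\leq a\leq k$, gives $k$ rational rotations that fix $v_1$ and send $v_2$ to distinct points. Clearing denominators, we obtain an integer $r\geq1$ and distinct $u_1,\dots,u_k\in\Z^3$ such that, with $u_0=rv_1$, each $\{0,u_0,u_a\}$ is isometric to $r\Delta$. Apply Lemma \ref{minor2} to
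\[\mathcal W=\{u_0\}\cup\{u_a-u_b:1\leq a,b\leq k,\ a\neq b\},\]
put $q_0=rq_1$, and define
\[\Lambda(g_1,g_2)=\E\,\frac1k\sum_{a=1}^k\int f\cdot T^{QMu_0}g_1\cdot T^{QMu_a}g_2.\]

Suppose that (ii) fails. Let $f_1$ be the conditional expectation of $f$ on the sets invariant under $Q\Z^3$, and let $f_2=f-f_1$. The spectral measure of $f_2$ is the restriction of $\rho$ to $\{Q\xi\neq0\}$. By Lemma \ref{minor2}, each $w\in\mathcal W$ therefore satisfies
\be\label{small}
\Bigl|\E\int f_2\cdot T^{QMw}f_2\Bigr|\leq2\eta\qquad\text{and}\qquad\bigl\|\E\,T^{QMw}f_2\bigr\|_2^2\leq2\eta.
\ee
Cauchy--Schwarz and the first bound in (\ref{small}) give
\[|\Lambda(f,f_2)|^2\leq\E\,\Bigl\|\frac1k\sum_{a=1}^kT^{QMu_a}f_2\Bigr\|_2^2\leq\frac1k+2\eta\leq3\eta.\]
Since $f_1$ is invariant under $Q\Z^3$ and $0\leq f_1\leq1$, the second bound gives $|\Lambda(f_2,f_1)|^2\leq2\eta$. Finally, $\Lambda(f_1,f_1)=\int ff_1^2=\int f_1^3\geq\ud(A)^3$. Adding the three terms,
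\[\Lambda(f,f)\geq\ud(A)^3-(\sqrt3+\sqrt2)\,\VE/4>\ud(A)^3-\VE.\]
Each triangle $\{0,QMu_0,QMu_a\}$ is isometric to $Qq_0\lm\Delta$, so (i) follows from (\ref{corr}). \qed

\section{Proof of Propositions \ref{P1} and \ref{P2}}\label{main}

\subsection{Proof of Proposition \ref{P1}}

Let $L$ be large in terms of $\VE$ and $\eta$. Let $\mathcal L$ be the set of primes $\ell\equiv1\pmod{20}$ in $[L,2L]$, so that $K=|\mathcal L|\gg L/\log L$. Put
\[t=\lceil10\log (2L)\rceil,\qquad P=5^{2t}=L^{O(1)},\qquad q=P\prod_{\ell\in\mathcal L}\ell.\]
Choose $\ell$ uniformly from $\mathcal L$, then choose $W_\ell$ as in Lemma \ref{modl}, and set $M=qW_\ell/(P\ell)\in\M_q$.

Given $\Xi$, write $q\Xi=B+\theta$, where $B$ is an integer matrix and $\theta$ has entries in $[0,1)$. Then
\be\label{avg}
\E\,e(\langle\Xi,M\rangle)=\frac1K\sum_{\ell\in\mathcal L}\phi_\ell(B,\theta),\qquad\text{where}\quad\phi_\ell(B,\theta)=\E\,e\Bigl(\frac{\langle B+\theta,W_\ell\rangle}{P\ell}\Bigr).
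\ee

\begin{lem}\label{few}
Fix $\ell\in\mathcal L$, $\theta$, and the class of $B$ modulo $P$. Then $|\phi_\ell(B,\theta)|>\VE/4$ for at most $32/\VE^2$ classes of $B$ modulo $\ell$.
\end{lem}

\begin{proof}
Write $1/(P\ell)=a/P+b/\ell$ with $a,b\in\Z$, so that $\ell\nmid b$. Then $\phi_\ell(B,\theta)=\E(G\psi_B)$, where $\psi_B=e(b\langle B,W_\ell\rangle/\ell)$ and $G$ is a random variable of modulus $1$ determined by the fixed data. Since $L$ is large, Lemma \ref{modl} gives $|\E\,\psi_B\overline{\psi_{B'}}|\leq\VE^2/32$ for $B\not\equiv B'\pmod\ell$. Suppose that $m$ distinct classes have the stated property. For suitable constants $c_B$ of modulus $1$, summing over these classes,
\[\frac{m^2\VE^2}{16}\leq\Bigl|\E\Bigl(G\sum_Bc_B\psi_B\Bigr)\Bigr|^2\leq\E\,\Bigl|\sum_Bc_B\psi_B\Bigr|^2\leq m+\frac{m^2\VE^2}{32}.\qedhere\]
\end{proof}

Fix a set of $O(\VE^{-9})$ matrices $\theta'$ that approximates every $\theta$ to within $\VE/300$ in each entry. The entries of $W_\ell/(P\ell)$ have modulus at most $1$, so replacing $\theta$ by its approximant changes $\phi_\ell$ by less than $\VE/4$.

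Call $\Xi$ \emph{bad} if the average (\ref{avg}) has modulus greater than $\VE$. For bad $\Xi$ we have $|\phi_\ell(B,\theta)|>\VE/2$, and hence $|\phi_\ell(B,\theta')|>\VE/4$, for all $\ell$ in some set $\mathcal L'\subseteq\mathcal L$ of size at least $\VE K/2$.

There are $O(\VE^{-9}P^92^K)$ possibilities for the triple $(\theta',\,B\bmod P,\,\mathcal L')$. Once the triple is fixed, Lemma \ref{few} confines each entry of $B$ to at most $32/\VE^2$ classes modulo each $\ell\in\mathcal L'$. Let $\mathcal C\subseteq\Z/q\Z$ be the set of all residues that occur as an entry of $B$ for some bad $\Xi$. By the Chinese Remainder Theorem,
\[\frac{|\mathcal C|}q\ll\VE^{-9}P^92^K\Bigl(\frac{32}{\VE^2L}\Bigr)^{\VE K/2}\leq\VE^{-9}L^{O(1)}2^{-K}\]
for large $L$. This tends to zero as $L\to\infty$. We may therefore take $Z=\bigcup_{c\in\mathcal C}[c/q,(c+1)/q]$, which is nonempty because $\Xi=0$ is bad. \qed

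\subsection{Proof of Proposition \ref{P2}}

Dirichlet's theorem gives coprime integers $r,b$ with $1\leq b\leq n^{1/4}$ and $|b\beta-r|\leq n^{-1/4}$. By hypothesis $b>H$, so both $b$ and $n$ are large when $H$ is. Below, $o(1)$ denotes a quantity that tends to zero as $H\to\infty$ with $Z$ fixed, uniformly in all other parameters.

\subsubsection{Reduction to a multiplicative function}
Note that $\chi_1$ is the non-principal character modulo $4$. Define a multiplicative function $g$ by setting, for $k\geq1$,
\[g(p^k)=\begin{cases}1+\chi_1(p)&\text{if $k=1$ or $p\mid2n$,}\\k+1&\text{otherwise.}\end{cases}\]
Every $x\in S_n$ has $|x_1|<\sqrt n$. If an odd prime $p$ divides both $n$ and $n-x_1^2$, then $p\mid x_1$, and so $p\nmid x_2+ix_3$ by primitivity. Unique factorization in $\Z[i]$ now shows that at most $4g(n-m^2)$ points of $S_n$ have $x_1=m$. It thus suffices to prove that
\be\label{goal}
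\sum_{|m|<\sqrt n}g(n-m^2)1_Z(\beta m)\ll(|Z|+o(1))\sqrt n\,\Pi(n).
\ee

Fix a non-negative trigonometric polynomial $\Phi$ with $\Phi\geq1$ on a neighbourhood of the closure of $Z$ and $\int\Phi\leq2|Z|$. Put $Y=\lceil n^{1/8}\rceil$, and cover the range of $m$ by disjoint intervals $I$ of $bY$ integers each, with total length $O(\sqrt n)$. On each $I$ we have $\beta m=\theta_I+rm/b+O(n^{-1/8})$ for some $\theta_I$. Hence
\[1_Z(\beta m)\leq\Phi_I(m):=\Phi(\theta_I+rm/b)\qquad(m\in I).\]

\subsubsection{Comparison with a product measure}
From here on, $\E$ and $\PP$ refer to Haar measure for $m\in\prod_p\Z_p$. Periodic functions on $\Z$ extend naturally to this group. Let $k_p=k_p(m)$ be the exponent of $p$ in $n-m^2$. For $k\geq 1$,
\be\label{tail}
\PP(k_p\geq k)\leq2p^{-\lceil k/2\rceil}\quad\text{for all }p,\qquad\PP(k_p\geq k)\leq2p^{-k}\quad\text{for }p\nmid2n.
\ee
Indeed, any two solutions $m,m'$ of the congruence satisfy $p^k\mid(m-m')(m+m')$, and when $p\nmid2n$ only one of the factors is divisible by $p$.

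Put $D=n^{1/100}$. For $d,w\leq D$, let $\mathcal E(d,w)$ be the event that $d\mid n-m^2$ and no prime $p<w$ divides $(n-m^2)/d$. We claim that
\be\label{sieve}
\sum_{m\in I}\Phi_I(m)1_{\mathcal E(d,w)}(m)\ll|I|\,\E\bigl(\Phi_I1_{\mathcal E(d,w)}\bigr).
\ee
We use Brun's upper bound sieve \cite[Theorem 2.2]{HR}: if $\omega(p)\leq2$ residue classes are removed modulo each prime $p<w$ from an interval of $Y'\geq w$ integers, then $O\bigl(Y'\prod_{p<w}(1-\omega(p)/p)\bigr)$ integers remain.

Split $I$ into progressions modulo $bd^2$. Each has $Y/d^2+O(1)\geq w$ terms. On each progression $\Phi_I$ is constant, and the conditions at the primes dividing $d$ either all hold throughout or fail throughout. Any other prime $p<w$ removes all or none of the progression if $p\mid b$, and removes at most two classes of its index if $p\nmid b$. Unless the progression is removed entirely, the product in the sieve bound is exactly the probability of $\mathcal E(d,w)$ conditioned on the class modulo $bd^2$. Summing over the classes gives (\ref{sieve}).

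\subsubsection{Splitting by the size of the prime factors}
For $|m|<\sqrt n$, write $n-m^2=p_1p_2\cdots$ with the primes in non-decreasing order, and let $d=p_1\cdots p_i$ be the longest initial product not exceeding $D$. For $u=1,2,4,\dots$ put $w_u=D^{1/(2u)}$. Say that $m$ has \emph{type $1$} if $d=n-m^2$ or $p_{i+1}\geq w_1$, and \emph{type $u\geq2$} if $w_u\leq p_{i+1}<w_u^2$.

Every $m$ has a type. If it has type $u$, then $m\in\mathcal E(d,w_u)$ and every prime factor of $d$ is at most $w_u^2$. If $u\geq2$, then also $d>D^{1/2}=w_u^u$.

Consider first the types with $\log w_u<2000$. Here $D^{1/2}<d\leq D$ and the prime factors of $d$ are bounded. There are $(\log n)^{O(1)}$ such $d$, and by (\ref{tail}) each divides $n-m^2$ for $O(\sqrt{n/d})$ values of $m$ in our range. As $g$ is at most the divisor function, these types contribute $O(n^{1/2-1/500})$ to (\ref{goal}). This is acceptable because $\Pi(n)\gg1/\log n$.

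Now fix one of the remaining types $u$, and put $w=w_u$ and $\sigma=200/\log w\leq1/10$. If $m$ has this type, then $n-m^2$ has at most $200u$ prime factors $p\geq w$, counted with multiplicity, and $d^\sigma\geq\exp(200(u-1))$. Since $g(p^k)\leq2^k$,
\[g(n-m^2)\leq2^{200u}g(d_{<w})\ll2^{-u}d^\sigma g(d_{<w}),\]
where $d_{<w}$ is the part of $d$ composed of primes below $w$. Apply (\ref{sieve}) for each $d$, and afterwards drop the restriction $d\leq D$. This bounds the contribution of type $u$ to (\ref{goal}) by a constant times
\be\label{typeu}
2^{-u}\sum_I|I|\,\E\Bigl(\Phi_I\prod_ph_p\Bigr),\qquad\text{where}\quad
h_p=\begin{cases}g(p^{k_p})p^{\sigma k_p}&\text{if }p<w,\\ \sum_{0\leq k\leq k_p}p^{\sigma k}&\text{if }w\leq p\leq w^2,\\1&\text{if }p>w^2.\end{cases}
\ee

\subsubsection{The local factors}
The variables $h_p$ are independent. For odd $p$ we have $\PP(k_p\geq1)=\bigl(1+\bigl(\frac np\bigr)\bigr)/p$. Together with (\ref{tail}) and the definition of $g$, this gives
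\[\E\,g(p^{k_p})=1+\frac{\chi_1(p)+\chi_n(p)}p+O(p^{-2})\]
for every $p$. When $p\leq w^2$ we have $p^\sigma\ll1$, and since $\sigma\leq1/10$ it follows that
\[\sum_{k\geq1}k(k+1)p^{\sigma k-\lceil k/2\rceil}\ll1/p.\]
Using $p^{\sigma k}-1\leq\sigma k\,p^{\sigma k}\log p$, we deduce that $\E h_p=\E\,g(p^{k_p})+O(\sigma p^{-1}\log p)$ for $p<w$. Also $\E h_p=1+O(1/p)$ for $w\leq p\leq w^2$. Now apply $1+a\leq\exp a$, Mertens' estimates, and the boundedness of the partial sums of $\sum\chi_1(p)/p$. We find that
\be\label{mean}
\prod_p\E h_p\ll\exp\Bigl(\sum_{p<w}\frac{\chi_n(p)}p\Bigr)\ll\frac{\log n}{\log w}\,\Pi(n)\ll u\,\Pi(n).
\ee
The same calculation gives the same bound when any one factor is omitted from the product.

Next let $\psi$ be a character of $\Z_p$ of order $p^k$, with $k\geq1$. We have $h_p\leq(k_p+1)p^{k_p/10}$, so (\ref{tail}) gives $\E\bigl((h_p+1)1_{k_p\geq j}\bigr)\ll p^{-j/3}$ for $j\geq1$. If $k=1$, then $\E(h_p\psi)=\E((h_p-1)\psi)$, and $h_p-1$ vanishes where $k_p=0$. If $k\geq2$, then $h_p1_{k_p<k-1}$ depends only on $m$ modulo $p^{k-1}$, and so is orthogonal to $\psi$. In both cases
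\be\label{four}
\E(h_p\psi)\ll p^{-k/6}.
\ee

Finally, expand $\Phi$ in (\ref{typeu}) into its finitely many frequencies $j$. The term $j=0$ is bounded by (\ref{mean}). For $j\neq0$, the character $m\mapsto e(jrm/b)$ has order at least $H/|j|$, so the largest prime power dividing its order tends to infinity with $H$. Use (\ref{four}) at that prime, and (\ref{mean}) for the product over all other primes. This yields
\[\E\Bigl(\Phi_I\prod_ph_p\Bigr)\ll(|Z|+o(1))\,u\,\Pi(n),\]
uniformly in $u$ and $I$. Since $\sum_I|I|\ll\sqrt n$ and $\sum_uu2^{-u}\ll1$, summing (\ref{typeu}) over the types proves (\ref{goal}). \qed

\end{document}
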